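\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=31mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\SL}{\operatorname{SL}}

\title[No linear search bound for three cubes]
{No Linear Search Bound for Sums of Three Cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for some $\delta>0$, there are infinitely many positive
integers $n\not\equiv\pm4\pmod9$ for which $x^3+y^3+z^3=n$ has no integer
solution with $\max(|x|,|y|,|z|)\leq n^{1+\delta}$.  Thus the equation has
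no linear search bound, in contrast with its analogue over $\mathbb F_q[t]$.
The proof combines a deficit of local solutions with a count of integer
points near the Fermat cubic.  The count uses the effective equidistribution
theorem of Lindenstrauss, Mohammadi, Wang and Yang.
\end{abstract}

\maketitle

\section{Introduction}

A positive integer $n$ is called admissible if $n\not\equiv\pm4\pmod9$.
Heath-Brown conjectured that every admissible integer is a sum of three
integer cubes \cite{HB}.  Solutions can be hard to find: the first one found
for $n=33$ has sixteen-digit entries \cite{Booker}.  This raises the problem
of how far one must search in terms of $n$.  Trivially, one must go as far
as $(n/3)^{1/3}$.  Diaconu proved that, for each fixed $\lambda$, the range
$\lambda n^{1/3}$ misses a positive proportion of the admissible integers;
see \cite[\S1]{Diaconu} and the account in \cite[\S1]{Wang}.  Browning, Glas
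and Wang proved the analogue over $\mathbb F_q[t]$
\cite[Theorem~1.2]{BGW}.  In the other direction, a conjecture of
Hooley--Manin type implies that $\lambda(n)n^{1/3}$ suffices for almost all
admissible $n$ whenever $\lambda(n)\to\infty$ \cite[\S1]{Wang}.  To our
knowledge, it has remained open whether $O_\eps(n^{1/3+\eps})$, or at least
$O(n)$, suffices for all admissible $n$.  We show that neither does.

We write $F(x,y,z)=x^3+y^3+z^3$, and call $\max(|x|,|y|,|z|)$ the height of
$(x,y,z)$.  Let $h(n)$ be the least height of an integer solution of $F=n$,
with $h(n)=\infty$ if there is no solution.

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ with the following property.  For
all large $X$, at least
\[
 X\exp\bigl(-(\log\log X)^3\bigr)
\]
squarefree admissible integers $n\leq X$ satisfy $h(n)>X^{1+\delta}$.
\end{theorem}

\begin{corollary}\label{cor:linear}
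Infinitely many admissible integers satisfy $h(n)>n^{1+\delta}$.  In
particular, there is no constant $C$ such that every admissible $n$ is a sum
of three cubes of integers of absolute value at most $Cn$.
\end{corollary}

\begin{proof}
The integers in Theorem~\ref{thm:main} satisfy
$h(n)>X^{1+\delta}\geq n^{1+\delta}$, and their number tends to infinity
with $X$.
\end{proof}

The exponent $1$ is a natural threshold.  Serre and Vaserstein showed that,
if $3\nmid q$ and $q\notin\{2,4,7,13,16\}$, then every $n\in\mathbb F_q[t]$
is the sum of the cubes of three linear polynomials in $n$
\cite{Vaserstein}.  The analogue of Corollary~\ref{cor:linear} is therefore
false in these rings.

The arithmetic mechanism is as follows.  For a prime $p$, let $\nu(p)$ be the
number of points on the curve $F=0$ in $\mathbb P^2(\mathbb F_p)$, and put
$\nu(M)=\prod_{p\mid M}\nu(p)$ for squarefree $M$.  On average, a multiple of
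$M$ of size $X$ should have $O(M^{-1}\nu(M)\log X)$ non-trivial primitive
representations of height at most $X^{1+\delta}$.  Many primes satisfy
$\nu(p)\leq p+1-\sqrt p$, so a very small modulus $M$ is enough to overcome
the factor $\log X$.  Passing to a progression of small local density is the
method of \cite{Diaconu} and \cite[\S2]{BGW}, and Beyer de Ryke \cite{Beyer}
applies it to cube-full summands.  In those works the modulus is fixed and
the variables are $O(X^{1/3})$.  Our task is to prove the expected upper
bound in a far thinner region, uniformly in $M$.

\paragraph*{Outline of the paper.}
A triple of height about $T$ with $|F|\leq X$ lies close to the cone $F=0$.
Following Elkies \cite{Elkies}, we cover this neighbourhood by thin boxes and
rescale each box to a cube.  This gives a curve in the space of unimodular
lattices, along which we must count short vectors.  Away from the flexes, the
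estimates of Huxley \cite{Huxley} and Vaughan and Velani \cite{VV} bound the
number of triples by $O(X+T^{1+\eps})$, which is too weak once $T\geq X$.
To go further we use the equidistribution theorem of Lindenstrauss,
Mohammadi, Wang and Yang \cite{LMWY}.

That theorem does not control the rare boxes which contain many coplanar
points.  Such a box determines a rational line that is nearly tangent to the
curve.  We count these lines by applying the theorem again, to the dual
curve.  Lines of small height are excluded by Euler's theorem that the only
rational points on the Fermat cubic are its three real flexes.

Section~2 constructs the rescaling maps.  Section~3 proves a mean-value
estimate for the resulting lattices, and Section~4 bounds the proportion that
contain a short vector.  Section~5 deduces the count for a fixed lattice, and
Section~6 proves the main theorem.  Section~7 discusses the role of the
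exponent $1$.

We do not compute $\delta$, and we do not prove that the integers in
Theorem~\ref{thm:main} have any representation.  Whether $h(n)$ is bounded by
some fixed power of $n$ for all admissible $n$ remains open.

\section{The Fermat curve and its frames}

We first choose coordinates that can be used uniformly near a flex.  With
$u=x-y$ and $w=x+y$, we have
\begin{equation}\label{eq:G}
 4F(x,y,z)=w^3+3u^2w+4z^3.
\end{equation}
Let $\phi$ be the real analytic function on $\R$ defined by
$\phi^3+3\phi+4\tau^3=0$.  Thus the curve is $w/u=\phi(z/u)$, and
$\phi(\tau)=-\frac43\tau^3+O(\tau^9)$.  The flexes satisfy $xyz=0$, so
$\phi''$ vanishes only at $0$ and $\pm1$.  For
$\eta\in\{\frac12,\frac14,\frac18,\ldots\}$, put
\[
 f(s)=\eta^{-3}\phi(\eta s),\qquad s\in I=[\tfrac12,1].
\]
This family extends analytically to $\eta\in[0,\frac12]$, with
$f(s)=-\frac43s^3$ at $\eta=0$.  Each derivative of $f$ is therefore $O(1)$,
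and integrating $\phi''(\tau)\asymp-\tau$ gives
\begin{equation}\label{eq:f}
 |f|\asymp|f''|\asymp|sf'-f|\asymp1\qquad\text{on }I.
\end{equation}
No implied constant in this paper depends on $\eta$.

For $v=(v_0,v_1,v_2)$, define $b(s)\in\SL_3(\R)$ by
\[
 b(s)v=f''(s)^{1/3}
 \left(\frac{v_2-f(s)v_0+f'(s)(sv_0-v_1)}{f''(s)},\ sv_0-v_1,\ v_0\right).
\]
Let $J(p_1,p_2,p_3)=(p_3,-p_2,p_1)$, and put $b^*(s)=Jb(s)^{-\mathsf T}$.
Explicitly,
\begin{equation}\label{eq:dual}
 b^*(s)\ell=f''(s)^{-1/3}\bigl(\psi_\ell(s),\psi_\ell'(s),\psi_\ell''(s)\bigr),
 \qquad \psi_\ell(s)=\ell_0+\ell_1s+\ell_2f(s).
\end{equation}
We also need the matrices
\[
 a_K=\begin{pmatrix}K&0&0\\0&1&0\\0&0&K^{-1}\end{pmatrix},\qquad
 N=\begin{pmatrix}0&1&0\\0&0&1\\0&0&0\end{pmatrix},\qquad
 u_\theta=\exp(\theta N).
\]
Both $a_K$ and $u_\theta$ preserve the form
$Q_0(p)=p^{\mathsf T}Jp=2p_1p_3-p_2^2$.  For $0<r\leq1$, our two frames are
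\[
 g_r(s)=a_{1/r}b(s),\qquad g_r^*(s)=a_{1/r}b^*(s)=Jg_r(s)^{-\mathsf T}.
\]

\begin{lemma}\label{lem:frames}
The following statements hold for $g$, and also with $g^*$ in place of $g$.
\begin{enumerate}
\item If $K\geq1$, $0<\rho\leq1$, $|\theta|\leq1$ and $s,s+\rho\theta\in I$,
then
\begin{equation}\label{eq:shear}
 g_{\rho/K}(s+\rho\theta)=\bigl(1+O(K^2\rho)\bigr)a_Ku_\theta g_\rho(s).
\end{equation}
\item Every real ternary quadratic form $q$ satisfies
\[
 \sup_{s\in I}|q(g_\rho(s)^{-1}e_3)|\gg\rho^{-2}\|q\|,\qquad e_3=(0,0,1).
\]
\item There is an absolute $\gamma>0$ with the following property.  If
$\Psi(s)$ is the maximum of the absolute values of finitely many linear
combinations of the coefficients of $q\circ g_\rho(s)^{-1}$, and
$\Psi\not\equiv0$, then
\[
 \meas\{s\in U:\Psi(s)\leq\lambda\}\ll(\lambda/\sup\nolimits_U\Psi)^\gamma|U|
\]
for every interval $U\subseteq I$ and every $\lambda>0$.
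\end{enumerate}
\end{lemma}

\begin{proof}
Differentiation shows that $b'=(N+\Delta)b$, where $\Delta(s)$ is diagonal
and bounded.  The same holds for $b^*$.  Hence
$G(\theta)=g_\rho(s+\rho\theta)g_\rho(s)^{-1}$ satisfies $G'=(N+O(\rho))G$
and $G(0)=1$, so $G(\theta)=(1+O(\rho))u_\theta$.  Conjugation by $a_K$
multiplies entries by at most $K^2$.  This proves (1).

We have $g_\rho(s)^{-1}e_3=\rho^{-1}b(s)^{-1}e_3$, and $b(s)^{-1}e_3$ is
proportional to $(1,s,f(s))$.  For every $\eta\in[0,\frac12]$, these points
form an arc of the irreducible cubic
$\eta^6v_2^3+3v_0^2v_2+4v_1^3=0$.  Similarly, $b^*(s)^{-1}e_3$ is
proportional to the tangent line
\begin{equation}\label{eq:tangent}
 t(s)=(sf'(s)-f(s),\,-f'(s),\,1).
\end{equation}
Neither arc lies on a conic; for the second this follows from biduality.
Compactness in $\eta$ and $q/\|q\|$ gives (2).

Up to a common factor of modulus $\asymp1$, the entries of $g_\rho(s)^{-1}$
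are polynomials of bounded degree in $s,f,f',f''$.  Each linear combination
in (3) is therefore such a factor times $\xi(\eta s)$, where $\xi$ lies in a
fixed finite-dimensional space of analytic functions on $\R$.  By
\cite[Proposition~3.4]{KM}, the functions in this space satisfy the asserted
inequality uniformly on all sufficiently short subintervals of
$[0,\frac12]$.  A longer interval splits into $O(1)$ short ones of length
$\asymp1$, on each of which $\sup|\xi|\asymp\|\xi\|$.  The inequality is
preserved by dilating the variable and by taking maxima.  This proves (3).
\end{proof}

The functions in \eqref{eq:dual} satisfy a sharper sublevel estimate:
\begin{equation}\label{eq:sublevel}
 \meas\{s\in I:|\psi_\ell(s)|\leq\lambda\}\ll(\lambda/|\ell|)^{1/2}.
\end{equation}
Indeed, by \eqref{eq:f}, one of $\psi_\ell''$, $\psi_\ell'$ and $\psi_\ell$
has modulus $\gg|\ell|$ throughout $I$.  The next lemma is the only place
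where we use the rational points of the curve.

\begin{lemma}\label{lem:euler}
If $\ell\in\Z^3\setminus\{0\}$ and $s\in I$, then
\[
 |\psi_\ell(s)|+|\psi_\ell'(s)|\gg\eta^{18}|\ell|^{-5}.
\]
\end{lemma}

\begin{proof}
Let $\lambda$ denote the left side.  Then $\ell=\ell_2t(s)+O(\lambda)$, with
$t(s)$ as in \eqref{eq:tangent}.  Under the substitution
$v=(u,z/\eta,w/\eta^3)$, the linear form $\ell$ becomes
$\tilde\ell=(\ell_0,\ell_1/\eta,\ell_2/\eta^3)\in\Z^3$, and $t(s)$ becomes a
tangent line of the cubic \eqref{eq:G}.  Let $F^*$ be an integral sextic form
defining the dual curve of this cubic.  It follows that
\[
 |F^*(\tilde\ell)|\ll\eta^{-18}\lambda|\ell|^5.
\]
This proves the lemma unless $F^*(\tilde\ell)=0$.

In that case $\tilde\ell$ is a rational tangent line.  Its point of contact
is a repeated root of a rational binary cubic, and so is rational.  By
Euler's theorem, $\tilde\ell$ is proportional to $x+y$, $x+z$ or $y+z$.
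Hence $|\psi_\ell(s)|/|\ell|$ is comparable to $|f(s)|$ or to
$|\phi(\eta s)+2\eta s\pm1|$.  A flex tangent meets the cubic only at its
flex, so $\phi(\tau)+2\tau\pm1$ has no zero in $[0,\frac12]$.  Thus
$\lambda\gg1$.
\end{proof}

\section{A mean-value estimate}

We next bound the average distortion of a lattice along a frame.  In this
section and the next, we use only Lemma~\ref{lem:frames}, so all statements
hold for both $g$ and $g^*$.

Let $\X=\SL_3(\R)/\SL_3(\Z)$ be the space of unimodular lattices in $\R^3$.
For $\Lambda\in\X$, let $\lambda_1\leq\lambda_2\leq\lambda_3$ be its
successive minima, let $\Lambda^*$ be its dual, and put
\[
 \alpha(\Lambda)=\lambda_1^{-1},\qquad
 A(\Lambda)=\max\bigl(\alpha(\Lambda),\alpha(\Lambda^*)\bigr).
\]
The theorems of Minkowski and Mahler give
$\lambda_1\lambda_2\lambda_3\asymp1$ and
$\alpha(\Lambda^*)\asymp\lambda_3$.  In particular, $A\gg1$.  Let
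$P(\Lambda,B)$ count the primitive vectors of $\Lambda$ of length at most $B$.

\begin{lemma}\label{lem:P}
For $\Lambda\in\X$ and $B>0$,
\[
 P(\Lambda,B)\ll B^3
 +B^2\alpha(\Lambda^*)\mathbf1_{\alpha(\Lambda^*)\geq B^{-2}}
 +\mathbf1_{\alpha(\Lambda)\geq B^{-1}}.
\]
\end{lemma}

\begin{proof}
The count is $0$ if $B<\lambda_1$, and $2$ if $\lambda_1\leq B<\lambda_2$.
Otherwise it is $\ll\prod_i(1+B/\lambda_i)\ll B^2\alpha(\Lambda^*)+B^3$.
When $B^2\alpha(\Lambda^*)<1$, this term is absorbed by the last indicator.
\end{proof}

Fix $L\in\X$.  For a dyadic interval $U\subseteq I$ with left endpoint $s_U$,
write
\[
 \Lambda_U=g_{|U|}(s_U)L.
\]
By \eqref{eq:shear} with $K=1$, we have
$A(g_{|U|}(s)L)\asymp A(\Lambda_U)$ for $s\in U$.  The following is a version
of the integral inequalities of Eskin, Margulis and Mozes \cite{EMM}.

\begin{lemma}\label{lem:step}
Let $\beta\in\{\frac12,1\}$, let $K\geq2$ be a power of $2$, and suppose that
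$K^2|U|\leq1$.  If $U_1,\ldots,U_K$ divide $U$ into equal parts, then
\[
 \frac1K\sum_{i=1}^KA(\Lambda_{U_i})^\beta
 \ll K^{\beta-1}(\log K)A(\Lambda_U)^\beta+K^2.
\]
\end{lemma}

\begin{proof}
Put $\Lambda=\Lambda_U$.  By \eqref{eq:shear}, it is enough to bound
$\int_0^1A(a_Ku_\theta\Lambda)^\beta\,d\theta$.  For a unit vector $v$, the
first coordinate $p(\theta)$ of $u_\theta v$ is a polynomial of degree at
most $2$ and norm $\asymp1$.  Hence $|p|\leq\lambda$ on a subset of $[0,1]$
of measure $O(\lambda^{1/2})$.  Since
$|a_Ku_\theta v|\gg K\max(|p(\theta)|,K^{-2})$, dyadic summation and
homogeneity give
\[
 \int_0^1|a_Ku_\theta v|^{-\beta}\,d\theta
 \ll K^{\beta-1}(\log K)|v|^{-\beta}\qquad(v\neq0).
\]
Now let $v$ be a shortest non-zero vector of $\Lambda$.  Every lattice vector
not parallel to $v$ has length at least $\lambda_2\gg A(\Lambda)^{-1/2}$.
Therefore
\[
 \alpha(a_Ku_\theta\Lambda)^\beta
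 \ll|a_Ku_\theta v|^{-\beta}+K^\beta A(\Lambda)^{\beta/2},
\]
and the last term is at most $K^{\beta-1}A(\Lambda)^\beta+K^2$.  The same
argument applies to the dual lattice, because
$(a_Ku_\theta\Lambda)^*=Ja_Ku_\theta J\Lambda^*$ and $J$ is an isometry.
\end{proof}

\begin{proposition}\label{prop:mean}
For $\eps>0$, $L\in\X$ and $0<r\leq\rho\leq1$,
\[
 \int_IA(g_r(s)L)\,ds\ll_\eps r^{-\eps}\sup_{s\in I}A(g_\rho(s)L).
\]
In particular, the integral is $O_\eps(r^{-\eps}A(L))$.
\end{proposition}

\begin{proof}
Let $K$ be a large power of $2$, depending on $\eps$.  Choose a dyadic length
$\rho_0\asymp_K\rho$ with $K^2\rho_0\leq1$.  Let $m_j$ be the mean of
$A(\Lambda_U)$ over the dyadic intervals of length $\rho_0K^{-j}$.
Lemma~\ref{lem:step} gives $m_{j+1}\leq K^\eps m_j+O(K^2)$, whence
$m_j\ll_\eps K^{\eps j}m_0$.  Changing the scale by a factor $\asymp_K1$
changes $A$ by a factor $\asymp_K1$.  It remains to choose $j\geq0$ with
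$\rho_0K^{-j}\asymp_Kr$.
\end{proof}

\section{An estimate for short vectors}

We now show that short vectors occur along a frame no more often than in a
random lattice, up to a constant factor.  Let $H=\operatorname{SO}(Q_0)^\circ$,
and let $m$ be the invariant probability measure on $\X$.  We use the case
$G=\SL_3(\R)$ of \cite[Theorem~1.1]{LMWY}.

\begin{theorem}[Lindenstrauss--Mohammadi--Wang--Yang]\label{thm:LMWY}
There are constants $C_0,\kappa_0>0$ and a Sobolev norm $\mathcal S$ with the
following property.  Let $\Omega\subset\X$ be compact, let $R$ be large in
terms of $\Omega$, and let $K\geq R^{C_0}$.  For each $\Lambda\in\Omega$, at
least one of the following holds.
\begin{enumerate}
\item For every $\varphi\in C_c^\infty(\X)$,
\[
 \left|\int_0^1\varphi(a_Ku_\theta\Lambda)\,d\theta-\int\varphi\,dm\right|
 \leq\mathcal S(\varphi)R^{-\kappa_0}.
\]
\item There is $\Lambda'\in\X$, at distance at most
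$R^{C_0}(\log K)^{C_0}K^{-2}$ from $\Lambda$, such that $H\Lambda'$ is a
periodic orbit of volume at most $R$.
\end{enumerate}
\end{theorem}

The distance is induced by a right-invariant metric on $\SL_3(\R)$.  In
\cite{LMWY} the threshold for $R$ depends explicitly on the starting point,
through its injectivity radius.  We use only its uniformity on compact sets.

We also need the following standard consequence of
\cite[Proposition~17.1]{EMV}.  If $\Lambda'$ lies in a fixed compact set and
$H\Lambda'$ is periodic of volume at most $R$, then
\begin{equation}\label{eq:disc}
 \text{$\sigma Q_0$ is a primitive integral form on $\Lambda'$ for some
 $0<\sigma\ll R^{C_1}$},
\end{equation}
where $C_1$ is absolute.  Indeed, that proposition bounds the discriminant of
a periodic orbit by a power of its volume.  In a reduced basis of $\Lambda'$,
the Lie algebra of $H$ is thus spanned by integer matrices of size
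$R^{O(1)}$.  Up to scalars, $Q_0$ is the only quadratic form that they
annihilate, and Cramer's rule gives \eqref{eq:disc}.

The next lemma shows that the second alternative is rare.  Its proof is a
form of the linearisation argument of Dani and Margulis \cite{DM}.  Fix five
linear forms in the coefficients of a ternary quadratic form whose common
kernel is $\R Q_0$, one of them being the coefficient of $p_3^2$.  Given
$\rho$, let $\Psi_q(s)$ be the maximum of their absolute values at
$q\circ g_\rho(s)^{-1}$.

\begin{lemma}\label{lem:avoid}
Let $\Omega\subset\X$ be compact, let $L\in\X$, $S\geq1$ and $\lambda>0$, and
let $\rho$ be smaller than a suitable absolute constant.  Let $\mathcal Q$ be
the set of primitive integral quadratic forms $q$ on $L$ with
$0<|\det q|\leq S$.  Then
\[
 \meas\{s\in I:g_\rho(s)L\in\Omega,\ \Psi_q(s)\leq\lambda
 \text{ for some }q\in\mathcal Q\}\ll_\Omega(S\lambda)^\gamma.
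\]
\end{lemma}

\begin{proof}
Put $\lambda'=c/S$, where $c>0$ is small in terms of $\Omega$.  We may assume
that $\lambda<\lambda'$.  Suppose that $g_\rho(s)L\in\Omega$ and
$\Psi_q(s)<\lambda'$.  Then
\[
 q\circ g_\rho(s)^{-1}=\sigma Q_0+O(\lambda'),
\]
and comparing determinants gives $|\sigma|\ll S$.  If $q'\in\mathcal Q$ has
the same property, write both forms in a reduced basis of $g_\rho(s)L$.
Their coefficient vectors are integral, and the $2\times2$ minors of this
pair of vectors are $O_\Omega(S\lambda')$.  The minors therefore vanish, and
$q'=\pm q$.

Each $q\in\mathcal Q$ has $|\det q|\geq\frac18$, so $\|q\|\gg1$.  By
Lemma~\ref{lem:frames}(2), $\sup_I\Psi_q>1$.  Every component $U$ of
$\{s\in I:\Psi_q(s)<\lambda'\}$ thus has $\sup_U\Psi_q=\lambda'$, and
Lemma~\ref{lem:frames}(3) gives
\begin{equation}\label{eq:component}
 \meas\{s\in U:\Psi_q(s)\leq\lambda\}\ll_\Omega(S\lambda)^\gamma|U|.
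\end{equation}
Only finitely many pairs $(q,U)$ occur, since the relevant forms are bounded
and their coefficient functions are analytic.  Choose a subfamily of the
intervals with the same union and with multiplicity at most two.  A point $s$
in the set to be estimated lies in a chosen interval.  By the first
paragraph, the form attached to that interval satisfies
$\Psi_q(s)\leq\lambda$.  Summing \eqref{eq:component} proves the lemma.
\end{proof}

\begin{proposition}\label{prop:short}
There is an absolute $\kappa\in(0,1)$ such that, if $0<r\leq1$, $L\in\X$,
$A(L)\leq r^{-\kappa}$ and $0<Y\leq r^{-\kappa}$, then
\[
 \meas\{s\in I:\alpha(g_r(s)L)\geq Y\}\ll Y^{-3}.
\]
\end{proposition}

\begin{proof}
We may assume that $Y\geq1$ and that $r$ is small.  By Lemma~\ref{lem:step}
with $\beta=\frac12$, there are a power $K_0$ of $2$ and a compact set
$\Omega=\{A\leq C\}$, both absolute, such that
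\begin{equation}\label{eq:contract}
 \frac1{K_0}\sum_{i=1}^{K_0}A(\Lambda_{U_i})^{1/2}
 \leq\frac12A(\Lambda_U)^{1/2}
\end{equation}
whenever $K_0^2|U|\leq1$ and $\Lambda_U\notin\Omega$.

Divide $I$ into dyadic intervals of a common length in
$(\frac12r^{4/5},r^{4/5}]$.  Stop at an interval $U$ if
$\Lambda_U\in\Omega$.  Otherwise divide it into $K_0$ equal parts, and repeat
for as long as the lengths are at least $r^{9/10}$.  There are
$\asymp\log(1/r)$ generations.  By \eqref{eq:contract}, the sum of
$|U|A(\Lambda_U)^{1/2}$ over the intervals not yet stopped is at least halved
in each generation.  It is initially $O_\eps(r^{-\kappa-\eps})$, by
Proposition~\ref{prop:mean}.  If $\kappa$ is small, the intervals that are
never stopped therefore have total length $O(r^{c_1})$, where $c_1>0$ is
absolute.

Put $R=r^{-c_2}$, where $c_2>0$ is a small absolute constant.  For each
stopped interval $U$, apply Theorem~\ref{thm:LMWY} to $\Lambda_U$ with
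\[
 K=|U|/r\in[r^{-1/10},r^{-1/5}].
\]
Suppose first that the second alternative holds.  Then
$\Lambda'=k\Lambda_U$ for some $k=1+O(r^{1/20})$ in $\SL_3(\R)$.  Put
$\rho=|U|$ and take $\sigma$ from \eqref{eq:disc}.  The form
$q=\sigma Q_0\circ kg_\rho(s_U)$ is primitive and integral on $L$, with
$0<|\det q|\ll R^{3C_1}$.  Since $u_\theta$ preserves $Q_0$, equation
\eqref{eq:shear} shows that, for all $s\in U$, we have
$\Psi_q(s)\ll R^{C_1}r^{1/20}$ and $g_\rho(s)L$ lies in a fixed compact set.
By Lemma~\ref{lem:avoid}, applied in each generation, these intervals have
total length
\[
 \ll(R^{4C_1}r^{1/20})^\gamma\log(1/r)\ll r^{\gamma/40}.
\]

Suppose next that the first alternative holds.  Let $\varphi$ be the
convolution of the indicator of $\{\alpha\leq Y/3\}$ with a fixed smooth
probability density supported close to the identity of $\SL_3(\R)$.  Then
$0\leq\varphi\leq1$, $\varphi$ vanishes where $\alpha\geq Y/2$, and
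$\mathcal S(\varphi)\ll Y^{C_2}$ for an absolute $C_2$.  Siegel's mean value
theorem gives $\int\varphi\,dm=1-O(Y^{-3})$.  Since $K^2|U|\leq r^{2/5}$,
equation \eqref{eq:shear} shows that
\[
 \alpha\bigl(g_r(s_U+|U|\theta)L\bigr)\geq Y
 \quad\Longrightarrow\quad\varphi(a_Ku_\theta\Lambda_U)=0.
\]
This happens for a proportion $O(Y^{-3}+Y^{C_2}R^{-\kappa_0})$ of
$\theta\in[0,1]$.  The required measure is consequently
\[
 \ll Y^{-3}+Y^{C_2}r^{c_2\kappa_0}+r^{c_1}+r^{\gamma/40},
\]
which is $O(Y^{-3})$ when $\kappa$ is small enough.
\end{proof}

\section{Counting with a fixed lattice}

We now use both frames.  Throughout this section,
\begin{equation}\label{eq:L}
 L=D^{-1/3}\Gamma,\qquad
 \text{where $\Gamma\subseteq\Z^3$ has index $D\geq\eta^{-1}$}.
\end{equation}
Thus $L^*\subseteq D^{-2/3}\Z^3$ and $A(L)\leq D$.  The dual of $g_r(s)L$ is
isometric to $g_r^*(s)L^*$.  Proposition~\ref{prop:short} does not cover very
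short vectors of this lattice, so we estimate them separately.

\begin{lemma}\label{lem:tail}
There is an absolute $\kappa_1>0$ such that, if $D\leq r^{-\kappa_1}$ and
$Y\geq r^{-\kappa}$, then
\[
 \meas\{s\in I:\alpha(g_r^*(s)L^*)\geq Y\}\ll Y^{-1-\kappa/40}.
\]
\end{lemma}

\begin{proof}
We may assume that $Y$ is large.  Take $\kappa_1=\kappa^2/80$, so that
$D\leq Y^{\kappa/80}$.  For $Z$ a power of $2$, let $\mathcal L_Z$ be the set
of primitive $\ell\in L^*$ with $Z\leq|\ell|<2Z$ such that
$|g_r^*(s)\ell|\leq1/Y$ for some $s\in I$.  At such a point $s$,
\begin{equation}\label{eq:near}
 |\psi_\ell(s)|\ll\frac rY,\qquad|\psi_\ell'(s)|\ll\frac1Y,\qquad
 Z\ll\frac1{rY}.
\end{equation}
Lemma~\ref{lem:euler}, applied to $D^{2/3}\ell$, gives
$Y^{-1}\gg D^{-22}Z^{-5}$.  Hence $Z\gg Y^{1/10}$ whenever $\mathcal L_Z$ is
non-empty.

For such $Z$, put $\mu=Y^{-\kappa/20}$ and $\rho=\mu/Z$.  Then
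$rY\mu\ll\rho\leq Y^{-1/10}$.  By \eqref{eq:dual} and \eqref{eq:near},
\[
 |g_\rho^*(s)\ell|\ll\frac r{Y\rho}+\frac1Y+\rho Z\ll\mu.
\]
By \eqref{eq:shear}, this bound persists at all points of $I$ within $\rho$
of $s$.  Thus, for an absolute constant $C\geq1$,
\[
 \rho\,\#\mathcal L_Z\leq\int_IP(g_\rho^*(s)L^*,C\mu)\,ds.
\]
Both $D$ and $\mu^{-1}$ are at most $\rho^{-\kappa}$.  We may therefore use
Lemma~\ref{lem:P}, estimating its second term by
Proposition~\ref{prop:mean} and its third by Proposition~\ref{prop:short}.
The integral is $O_\eps(\mu^3+\mu^2Dr^{-\eps})$, and so
\[
 \#\mathcal L_Z\ll_\eps Z\mu Dr^{-\eps}.
\]
By \eqref{eq:sublevel}, each $\ell\in\mathcal L_Z$ satisfies \eqref{eq:near}
on a set of measure $O((r/(YZ))^{1/2})$.  The required measure is thus
\[
 \ll_\eps\mu Dr^{-\eps}\sum_{Z\ll1/(rY)}(rZ/Y)^{1/2}
 \ll\mu Dr^{-\eps}Y^{-1}.
\]
With $\eps=\kappa_1$, we have $Dr^{-\eps}\leq Y^{\kappa/40}$, and the lemma
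follows.
\end{proof}

\begin{proposition}\label{prop:lattice}
Let $L$ be as in \eqref{eq:L}.  If $D\leq r^{-\kappa_1}$ and
$B\geq r^{\kappa_1}$, then
\[
 \int_IP(g_r(s)L,B)\,ds\ll B^3.
\]
\end{proposition}

\begin{proof}
Write $\alpha^*(s)=\alpha(g_r^*(s)L^*)$.  Sum dyadically over the size of
$\alpha^*$, using Proposition~\ref{prop:short} up to $r^{-\kappa}$ and
Lemma~\ref{lem:tail} beyond it.  For $Y\geq1$, this gives
\[
 \int_I\alpha^*(s)\mathbf1_{\alpha^*(s)\geq Y}\,ds\ll Y^{-2}+r^{\kappa^2/40}.
\]
In particular, $\int_I\alpha^*\ll1$, and Lemma~\ref{lem:P} settles the case
$B\geq1$.  If $r^{\kappa_1}\leq B<1$, the same lemma and
Proposition~\ref{prop:short} give the bound
\[
 \ll B^3+B^2(B^4+r^{\kappa^2/40})\ll B^3.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}

We first sum the preceding estimates over the arcs of the curve.  Let
$\mathcal N(X;M)$ be the number of primitive $(x,y,z)\in\Z^3$ of height at
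most $X^{1+\delta}$ such that
\[
 |F(x,y,z)|\leq X,\qquad M\mid F(x,y,z),\qquad(x+y)(y+z)(z+x)\neq0.
\]

\begin{proposition}\label{prop:count}
Let $\delta=\kappa_1/400$.  For large $X$ and squarefree $M\leq X^\delta$,
\[
 \mathcal N(X;M)\ll\frac{\nu(M)}{M^2}X\log X+X^{1-\delta}.
\]
\end{proposition}

\begin{proof}
A primitive triple with $M\mid F$ reduces to a point of the projective curve
modulo each prime dividing $M$.  It therefore lies in one of $\nu(M)$
sublattices of $\Z^3$ of index $M^2$.  These lattices meet at most $M\nu(M)$
residue classes modulo $M$.

Each class contains $O(X/M^3)$ triples of height at most $X^{1/3}$.  Divide
the remaining heights into dyadic ranges $(T/2,T]$.  If $T\leq X^{2/5}$, fix
the two coordinates of smallest modulus.  The third then lies in at most two
intervals of length $O(X/T^2)$, and $X/T^2\geq M$.  Each class again
contributes $O(X/M^3)$.  These ranges contribute
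$O(\nu(M)M^{-2}X\log X)$ in total.

Now let $X^{2/5}<T\leq2X^{1+\delta}$.  By symmetry, we may assume that $z$
has the smallest modulus, that $z\geq0$, and that $x\geq y$.  Then $x$ and
$y$ have opposite signs, since otherwise $|F|\geq(T/2)^3$.  Hence
\[
 u\asymp T,\qquad0\leq z/u\leq\tfrac12,\qquad w\neq0.
\]
The function $\omega^3+3\omega$ has derivative at least $3$, so \eqref{eq:G}
gives
\begin{equation}\label{eq:close}
 |w-u\phi(z/u)|\ll X/T^2.
\end{equation}
Put $\eta_1=(X/T^3)^{1/5}\leq X^{-1/25}$.  We distinguish three ranges of
$z/u$.

First suppose that $z/u\leq\eta_1$.  By \eqref{eq:close}, we have
$0<|w|\ll(X+z^3)/T^2$.  The triples with $z\leq X^{1/3}$ therefore number
$O(X^{4/3}/T)$.  If $Z<z\leq2Z$ with $X^{1/3}\leq Z\ll\eta_1T$, there are
$O(Z^3/T)$ choices for $(u,w)$, and then $O(1+X/Z^2)$ choices for $z$.  The
first range thus contributes
\begin{equation}\label{eq:first}
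 \ll X^{4/3}T^{-1}+\eta_1^3T^2+\eta_1X\ll X^{24/25}.
\end{equation}

For every other triple, there is $\eta\in\{\frac12,\frac14,\ldots\}$ with
$\eta>\eta_1$ and $s_0=z/(\eta u)\in I$.  Put
\[
 v=(u,z/\eta,w/\eta^3),\qquad r=\left(\frac X{\eta^3T^3}\right)^{1/2}\leq\eta.
\]
Equation \eqref{eq:close} says that $|v_2-f(s_0)v_0|\ll r^2T$.  Hence
$|g_r(s_0)v|\ll rT$, and by \eqref{eq:shear} the same holds at all $s\in I$
with $|s-s_0|\leq r$.  Suppose that the triple lies in a given sublattice of
$\Z^3$.  Let $\Gamma\subseteq\Z^3$ be the image of this sublattice under
$(x,y,z)\mapsto v$, and define $D$ and $L$ by \eqref{eq:L}.  The vector $v$
is primitive in $\Gamma$, so the number of these triples is at most
\begin{equation}\label{eq:average}
 r^{-1}\int_IP(g_r(s)L,B)\,ds,\qquad\text{where }B\asymp rTD^{-1/3}.
\end{equation}

Next suppose that $\eta\leq X^{-4\delta}$.  We ignore the congruence and take
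the sublattice to be $\Z^3$, so that $D=2\eta^{-4}$.  We claim that
\[
 |g_\eta(s)v|\gg\eta^{-1}\qquad(s\in I,\ v\in\Gamma\setminus\{0\}).
\]
If $v_2\neq0$, then $|g_\eta(s)v|\gg\eta|v|\geq\eta^{-2}$.  If $v_2=0$ and
$v_1\neq0$, then \eqref{eq:f} shows that one of the first two coordinates of
$b(s)v$ has modulus $\gg|v|\geq\eta^{-1}$.  If $v_1=v_2=0$, it shows that the
first coordinate has modulus $\gg1$.  This proves the claim.  The lattice
$g_\eta(s)L$ therefore has $\lambda_1\gg\eta^{1/3}$ and
$\lambda_3\ll\lambda_1^{-2}\ll\eta^{-2/3}$, whence
$A(g_\eta(s)L)\ll\eta^{-2/3}$.  By Lemma~\ref{lem:P} and
Proposition~\ref{prop:mean}, the quantity \eqref{eq:average} is
\begin{align}
 &\ll_\eps r^{-1}(B^3+B^2\eta^{-2/3}r^{-\eps}+1)\notag\\
 &\ll\eta X+(\eta XT)^{1/2}r^{-\eps}+(\eta T)^{3/2}X^{-1/2}
 \ll X^{1-5\delta/4}.\label{eq:second}
\end{align}
Here we took $\eps=\delta/8$ and used $r\geq X^{-2}$.

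Finally, suppose that $\eta>X^{-4\delta}$.  We use each of the $\nu(M)$
sublattices of index $M^2$ in turn.  Then
\[
 r\leq X^{-1/20},\qquad D=2\eta^{-4}M^2\leq2X^{18\delta},\qquad
 B\gg(X/T)^{1/2}D^{-1/3}\gg X^{-7\delta}.
\]
Since $r^{\kappa_1}\leq X^{-20\delta}$, Proposition~\ref{prop:lattice}
applies.  The contribution of this $\eta$ is
\begin{equation}\label{eq:third}
 \ll\nu(M)r^{-1}B^3\ll\eta\,\frac{\nu(M)}{M^2}X.
\end{equation}
There are $O(\log X)$ values of $T$, and $O(\log X)$ values of $\eta$ for
each.  Summing \eqref{eq:first}, \eqref{eq:second} and \eqref{eq:third}, and
using $\sum\eta\leq1$, proves the proposition.
\end{proof}

It remains to choose the modulus.

\begin{lemma}\label{lem:deficit}
There is $c>0$ such that, for all large $V$, some product $M$ of distinct
primes in $(V/2,V]$ satisfies
\[
 \frac{\nu(M)}M\leq\exp\left(-\frac{c\sqrt V}{\log V}\right).
\]
\end{lemma}

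\begin{proof}
The Fermat cubic has complex multiplication by $\Z[e^{2\pi i/3}]$.  For
$p\equiv1\pmod3$, write $\nu(p)=p+1-2\sqrt p\cos\theta_p$.  By Hecke's theorem
\cite{Hecke}, the angles $\theta_p$ are uniformly distributed in $[0,\pi]$.
Hence $\gg V/\log V$ primes in $(V/2,V]$ have $\theta_p\leq\pi/3$.  For each
of them,
\[
 \frac{\nu(p)}p\leq1-\frac1{\sqrt p}+\frac1p
 \leq\exp\left(-\frac1{2\sqrt V}\right).
\]
Let $M$ be their product.
\end{proof}

Wang and Zhang \cite{WZ} use primes with the opposite bias to produce
integers with many representations as sums of three cubes of primes.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:deficit} with $V=\frac12(\log\log X)^3$.  For large $X$,
\[
 M\leq4^V\leq X^{\delta/2},\qquad\frac{\nu(M)}M\leq(\log X)^{-2}.
\]
Consider the integers $n=3Mk\leq X$, where $k\geq1$ is squarefree and coprime
to $3M$.  They are squarefree and admissible.  Their number is at least
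\[
 \frac X{3M}\Biggl(\frac23-\sum_{p\neq3}\frac1{p^2}
 -\sum_{V/2<p\leq V}\frac1p\Biggr)-1\geq\frac X{12M},
\]
because the first sum is less than $0.35$ and the second tends to zero.

Every representation of such an $n$ is primitive, as $n$ is squarefree.  It
also satisfies $(x+y)(y+z)(z+x)\neq0$, as $n$ is not a cube.  By
Proposition~\ref{prop:count}, the number of these $n$ with
$h(n)\leq X^{1+\delta}$ is at most
\[
 \mathcal N(X;M)\ll\frac X{M\log X}+X^{1-\delta}=o\left(\frac XM\right).
\]
At least $X/(24M)$ of them therefore have $h(n)>X^{1+\delta}$.  Since
$24\cdot4^V\leq\exp((\log\log X)^3)$ for large $X$, the theorem follows.
\end{proof}

\section{A remark on the exponent one}

Theorem~\ref{thm:LMWY} and Euler's theorem are needed only to pass the
exponent $1$.  For heights at most $X^{1-\eps}$, take $\delta$ small in terms
of $\eps$.  In the third range above we then have $B\geq X^{\eps/3}$, so
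Lemma~\ref{lem:P} and Proposition~\ref{prop:mean} already give
\eqref{eq:third}.  This proves Theorem~\ref{thm:main} with $X^{1-\eps}$ in
place of $X^{1+\delta}$, without Sections~4 and~5.

Beyond the exponent $1$, some information about rational points is necessary.
The curve $x^3+y^3+2z^3=0$ has the rational point $(1:1:-1)$, which is not a
flex.  Its tangent line $x+y+2z=0$ gives the identity
\[
 (k+1)^3+(k-1)^3+2(-k)^3=6k.
\]
For this form, every positive multiple $n$ of $6$ has a primitive
representation of height at most $n$, however small its local densities may
be.  Lemma~\ref{lem:euler} excludes such lines for the sum of three cubes.

\end{document}
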